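# Exponential growth of the Fomin–Kirillov algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Fomin–Kirillov algebra $\mathcal E_n$ was recently shown to be infinite-dimensional for $n\ge 6$. We prove, over every field, that it has infinite Gelfand–Kirillov dimension for $n\ge6$ and exponential growth for $n\ge7$, and that its growth rate is asymptotic to $n$. In characteristics $0$ and $2$ the same holds for its Nichols quotient. The first two results extend to the Nichols algebras of simply laced Weyl groups, with the Coxeter number in place of $n$.

## 1. Introduction

The Fomin–Kirillov algebra $\mathcal E_n$ over a field $\Bbbk$ [FK] has generators $x_{ij}=-x_{ji}$ for $1\le i\ne j\le n$, and relations
$$x_{ij}^2=0,\qquad x_{ij}x_{kl}=x_{kl}x_{ij},\qquad x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij}=0,$$
where distinct letters denote distinct indices.

For a Weyl group $W$, let $V_W$ be the Yetter–Drinfeld module spanned by symbols $x_\alpha=-x_{-\alpha}$ indexed by the roots. Here $x_\alpha$ has degree $s_\alpha$, and $wx_\alpha=x_{w\alpha}$. Let $\mathcal B_W$ be its Nichols algebra [MS, Baz]. For $W=S_n$ we write $V_n$ and $\mathcal B_n$. There is a graded surjection $\mathcal E_n\to\mathcal B_n$.

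### Previous results

The algebra $\mathcal E_n$ is finite-dimensional for $n\le5$. For $n\ge 6$ the following is known.

- Bärligea [Bä] announced that $\mathcal E_n$ and $\mathcal B_n$ are infinite-dimensional. According to [A+, §1.3], that argument has a gap, which its author has acknowledged.
- Andruskiewitsch, Angiono, Heckenberger, Lentner, Reiher and Vendramin [A+] proved that both algebras are infinite-dimensional in characteristic $0$, by reduction to characteristic $3$.
- Zhang [Z] independently found, by computer, a primitive element of degree $14$ in $\mathcal E_6$ over $\mathbb C$. It follows that $\mathcal E_n$ contains a polynomial ring in one variable and that $\mathcal E_n\ne\mathcal B_n$.

In terms of growth, these theorems say that the Gelfand–Kirillov dimension is at least $1$. I know of no stronger lower bound in the literature.

### New results

For a graded algebra $A=\bigoplus_{m\ge0}A^m$, put
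$$d_A(m)=\sum_{j\le m}\dim A^j,\qquad \gamma(A)=\limsup_{m\to\infty}d_A(m)^{1/m}.$$
The algebra has *exponential growth* if $\gamma(A)>1$. Logarithms are natural.

**Theorem 1.** *Let $A=\mathcal E_n$ over an arbitrary field, or let $A=\mathcal B_n$ over a field of characteristic $0$ or $2$.*

*(a) If $n\ge6$, then $d_A(m)\ge2^{\lfloor\sqrt m/2\rfloor}$ for all $m$. In particular, $\operatorname{GKdim}A=\infty$.*

*(b) If $n\ge7$, then $\dim A^m\ge3^{m/47}$ for all $m$.*

*(c) If $n\ge7$, then*
$$n-8\sqrt{n\log n}\ \le\ \gamma(A)\ \le\ n-2.$$
*In particular, $\gamma(A)/n\to1$ as $n\to\infty$.*

**Theorem 2.** *Let $W$ be an irreducible simply laced Weyl group with Coxeter number $h$, and let $\operatorname{char}\Bbbk\in\{0,2\}$. If $h\ge6$, then $\operatorname{GKdim}\mathcal B_W=\infty$. If $h\ge7$, then $\mathcal B_W$ has exponential growth.*

**Corollary 3.** *The algebras in Theorem 1 satisfy no polynomial identity for $n\ge6$. For $n\ge7$ they are neither left nor right Noetherian.*

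Indeed, a finitely generated PI algebra has finite Gelfand–Kirillov dimension [Be]. A left or right Noetherian $\mathbb N$-graded algebra with finite-dimensional components has subexponential growth [SZ].

We do not decide whether the growth is exponential for $n=6$. We also make no claim about the Nichols algebras in odd characteristic.

### Method and credit

We reduce modulo $2$ and take Tate cohomology with respect to $(12)(34)$. Reduction of Nichols algebras modulo a prime is used in [HMV]. The Tate functor is the case $p=2$ of the functor in [A+, §2], and we verify the properties we need.

We then pass repeatedly to subalgebras generated by braided commutators (Lemma 7). This adapts a subquotient technique used for diagonal braidings in [AAH] and [AG, §3.1]. The main new ingredient is a configuration of six modules that reproduces itself under this operation, with dimensions multiplying and weights adding (Proposition 9). It forces exponential growth.

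The results on exponential growth use only basic properties of Nichols algebras. For Coxeter number $6$ we also use one theorem of Heckenberger and Schneider, stated in Section 4. No theorem of [Bä], [A+] or [Z] is assumed, and no computer calculation is used.

## 2. Conventions, reduction modulo 2, and the upper bound

A *module* over a finite group $G$ means a finite-dimensional Yetter–Drinfeld module. This is a representation $X=\bigoplus_{h\in G}X_h$ with $kX_h=X_{khk^{-1}}$. Elements of $X_h$ have *degree* $h$. The braiding is $\Psi(x\otimes y)=hy\otimes x$ for $x\in X_h$. If $S$ is an algebra in the Yetter–Drinfeld category, then $S\otimes S$ has the product
$$(x\otimes y)(x'\otimes y')=x(hx')\otimes yy'\qquad(y\in S_h).$$

The tensor algebra $T(X)$ has a coproduct $\Delta$ for which $X$ is primitive. The component $X^{\otimes r}\to X\otimes\dots\otimes X$ of the iterated coproduct is the quantum symmetrizer $\Omega_r$. It is a sum of $r!$ products of braidings, and $\Omega_2=1+\Psi$. The Nichols algebra is the braided Hopf algebra
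$$\mathcal B(X)=\bigoplus_{r\ge0}X^{\otimes r}/\ker\Omega_r.$$
As a graded algebra it depends only on the braided vector space $(X,\Psi)$.

**Lemma 4.** *For every field $\Bbbk$ and every $m$,*
$$\dim\mathcal E_n^m(\Bbbk)\ge\dim\mathcal E_n^m(\mathbb Q)\ge\dim\mathcal B_n^m(\mathbb Q),\qquad \dim\mathcal B_W^m(\mathbb Q)\ge\dim\mathcal B_W^m(\mathbb F_2).$$

*Proof.* The space $\mathcal E_n^m$ is the cokernel of an integer matrix, and $\dim\mathcal B_W^m$ is the rank of the integer matrix $\Omega_m$. The rank of an integer matrix over any field is at most its rank over $\mathbb Q$. The remaining inequality comes from the surjection $\mathcal E_n\to\mathcal B_n$. ∎

Field extensions do not change these dimensions. It therefore suffices to prove all lower bounds for Nichols algebras over $\mathbb F_2$.

If $A$ is generated by $A^1$, then $\dim A^m$ is submultiplicative in $m$. By Fekete's lemma, $\gamma(A)>1$ then implies $\dim A^m\ge\gamma(A)^m$ for all $m$. So for Theorem 1(b) it suffices to prove $\gamma\ge3^{1/47}$.

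**The upper bound in Theorem 1(c).** We use the easy half of the Fomin–Procesi decomposition [FP]. Let $\mathcal C\subset\mathcal E_n$ be the subalgebra generated by $x_{1n},\dots,x_{n-1,n}$. For distinct $i,j,k<n$ we have
$$x_{ij}x_{jn}=x_{jn}x_{in}+x_{in}x_{ij},\qquad x_{ij}x_{kn}=x_{kn}x_{ij}.$$
Together with $x_{ij}=-x_{ji}$, this gives $x_{ij}\mathcal C\subset\mathcal C+\mathcal Cx_{ij}$. Hence multiplication $\mathcal C\otimes\mathcal E_{n-1}\to\mathcal E_n$ is onto.

The algebra $\mathcal C$ is spanned by words in $n-1$ letters with no two equal adjacent letters. By induction, the Hilbert series of $\mathcal E_n$ is coefficientwise at most
$$\prod_{k=0}^{n-2}\frac{1+t}{1-kt}.$$
Thus $\gamma(\mathcal B_n)\le\gamma(\mathcal E_n)\le n-2$ for $n\ge 3$.

**From now on the ground field is $\mathbb F_2$.**

## 3. Comparing Nichols algebras

A *weighted module* is a module with a decomposition into submodules labelled by positive integers, called weights. Weights add in tensor products. We grade $\mathcal B(X)$ by total weight and write $\mathcal B(X)^m$ for the part of weight $m$.

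We write $X\{w\}$ for $X$ placed in weight $w$, and $kX$ for the direct sum of $k$ copies of $X$. The one-dimensional module with trivial action and trivial degree is $\mathbf 1$. The direct sum of the composition factors of $X$, with their weights, is $X^{\rm ss}$.

For weighted modules, possibly over different groups, define
$$X\succeq Y\quad\Longleftrightarrow\quad\dim\mathcal B(X)^m\ge\dim\mathcal B(Y)^m\ \text{ for all }m.$$
This relation is transitive.

**Lemma 5.** *We have $X\succeq Y$ in each of the following cases.*

1. *$Y\subset X$ is a weight-graded subspace with $\Psi(Y\otimes Y)=Y\otimes Y$.*
2. *$Y$ is the associated graded module of a filtration of $X$ by weighted submodules.*

*Proof.* In case 1, the symmetrizers of $Y$ are restrictions of those of $X$. In case 2, the symmetrizers of $X$ preserve the tensor product filtrations and induce the symmetrizers of $Y$. Neither restriction nor passage to the associated graded map increases the rank in any weight. ∎

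**Lemma 6.** *Let $S\neq 0$ be a weight-graded algebra in the Yetter–Drinfeld category, and let $U\subset S$ be a weighted submodule. Suppose there is an algebra map $\delta:S\to S\otimes S$ with $\delta(u)=u\otimes1+1\otimes u$ for all $u\in U$. Then $\dim S^m\ge\dim\mathcal B(U)^m$ for all $m$.*

*Proof.* Let $\pi:T(U)\to S$ be the natural map. Then $(\pi\otimes\pi)\Delta=\delta\pi$, so $I=\ker\pi$ is a weight-graded coideal.

Let $0\ne f\in I^m$, and let $f_r\in U^{\otimes r}$ be its component of greatest tensor length. The reduced coproduct, iterated to give $r$ tensor factors, kills all shorter tensors. It therefore sends $f$ to $\Omega_rf_r$. Since $I$ is a coideal, $\pi^{\otimes r}$ kills this element. But $\pi$ is injective on $U$, so $\Omega_rf_r=0$.

Thus the associated graded space of $I^m$ for the length filtration lies in $\bigoplus_r\ker\Omega_r$. Consequently $\dim(T(U)/I)^m\ge\dim\mathcal B(U)^m$. ∎

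For $x\in X_h$ and $u\in\mathcal B(X)$, put $\operatorname{ad}_xu=xu+(hu)x$. Write $\Delta u=u\otimes1+\sum u'\otimes u''$, with each $u''$ homogeneous of a degree $k$ that depends on the term. Expanding both products gives
$$\Delta(\operatorname{ad}_xu)=\operatorname{ad}_xu\otimes1+\sum\Big(xu'\otimes u''+(hu')(hkh^{-1}x)\otimes hu''+hu'\otimes\operatorname{ad}_xu''\Big).\tag{1}$$

**Lemma 7 (contraction).** *Let $A,B,C$ be weighted modules over one group, and let $r\ge1$. Put $Z=(\operatorname{ad}A)^r(B)\subset\mathcal B(A\oplus B)$. Then*
$$A\oplus B\oplus C\ \succeq\ Z\oplus C.$$

*Proof.* Let $R=\mathcal B(A\oplus B\oplus C)$, and let $\mathcal B(A)^+$ be the augmentation ideal of its subalgebra $\mathcal B(A)$. By (1) and induction on $r$,
$$\Delta z\in z\otimes1+1\otimes z+\mathcal B(A)^+\otimes R\qquad(z\in Z).\tag{2}$$

Give $A,B,C$ the *charges* $1,-r,0$. This defines a $\mathbb Z$-grading $R=\bigoplus_j R_{(j)}$ compatible with the product and the coproduct. The space
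$$Q=\bigoplus_{j\ge0}R_{(j)}\otimes R_{(-j)}$$
is a subalgebra of $R\otimes R$. Its projection $p$ onto the summand $j=0$ is an algebra map.

Let $S$ be the subalgebra of $R$ generated by $Z\oplus C$. These generators have charge $0$, and $\mathcal B(A)^+$ has positive charges. By (2), $\Delta(S)\subset Q$, and $\delta=p\Delta$ sends each generator $u$ to $u\otimes1+1\otimes u$. Hence $\delta$ is an algebra map $S\to S\otimes S$, and Lemma 6 applies. ∎

For $r=1$, the map $\Omega_2$ identifies $(\operatorname{ad}A)(B)$ with
$$[A,B]:=(1+\Psi^2)(A\otimes B).$$
This bracket is additive in each variable.

## 4. Three colours

Let $g=(12)(34)$, and let $\Gamma$ be its centralizer in $S_4$. This is a dihedral group of order $8$ with centre $\{1,g\}$. Its noncentral conjugacy classes are the three *colours*
$$\mathsf a=\{(12),(34)\},\qquad\mathsf b=\{(13)(24),(14)(23)\},\qquad\mathsf c=\{(1324),(1423)\}.$$
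Each is a coset of the centre. Elements of the same colour commute. If $s$ and $t$ have different colours, then $sts^{-1}=gt$, and $st$ has the third colour.

For a colour $\mathsf e$, let $M_{\mathsf e}$ be the module over $\Gamma$ with basis $(v_s)_{s\in\mathsf e}$, where $v_s$ has degree $s$ and $\Gamma$ acts by conjugation. For a weighted module $X$ over $G$, put
$$\mathsf eX=M_{\mathsf e}\otimes X.$$
This is a module over $\Gamma\times G$, with the weights of $X$. We also regard $X$ itself as a module over $\Gamma\times G$, with trivial $\Gamma$-action and trivial $\Gamma$-degree. Finally, put $X*Y=(X\otimes Y)^{\rm ss}$.

**Lemma 8.** *Let $X,Y$ be weighted modules over $G$, and let $C$ be one over $\Gamma\times G$. The following statements hold, and remain true after any permutation of the colours.*

1. $(\operatorname{ad}X)^r(\mathsf aY)\cong\mathsf a\big((\operatorname{ad}X)^r(Y)\big)$.
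2. $[M_{\mathsf a},M_{\mathsf b}]\cong M_{\mathsf c}$.
3. $[\mathsf aX,\mathsf bY]\oplus C\succeq\mathsf c(X*Y)\oplus C$.

*Proof.* (1) Consider tensors with one factor in $\mathsf aY$ and all other factors in $X$. On such tensors, every braiding acts as the corresponding braiding for $X\oplus Y$ and carries the vector of $M_{\mathsf a}$ along unchanged. The same is then true of iterated commutators and of symmetrizers.

(2) On $L=M_{\mathsf a}\otimes M_{\mathsf b}$, the map $J=\Psi^2$ is $v_s\otimes v_t\mapsto v_{gs}\otimes v_{gt}$. It is an involution that fixes none of the four basis vectors. Hence $K=\operatorname{im}(1+J)$ equals $\ker(1+J)$, and $K\cong L/K$. Moreover, $K$ is the kernel of the surjective morphism $L\to M_{\mathsf c}$ given by $v_s\otimes v_t\mapsto v_{st}$. Thus $K\cong L/K\cong M_{\mathsf c}$.

(3) Put $Z=X\otimes Y$. Let $\mu$ be the map $\Psi^2$ on $Z$, and put $\nu=1+\mu$. Then $[\mathsf aX,\mathsf bY]$ is isomorphic to the image $I$ of $1+J\otimes\mu$ on $L\otimes Z$.

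Since $J$ induces the identity on $L/K$, the projection $L\otimes Z\to(L/K)\otimes Z$ maps $I$ onto $(L/K)\otimes\operatorname{im}\nu$. On $L\otimes\ker\nu$, the operator $1+J\otimes\mu$ equals $(1+J)\otimes1$. So $I$ contains $K\otimes\ker\nu$, and the projection kills this submodule.

Therefore $I$ has a filtration in which both $\mathsf c(\ker\nu)$ and $\mathsf c(\operatorname{im}\nu)$ occur as factors. Since $(\ker\nu\oplus\operatorname{im}\nu)^{\rm ss}\cong Z^{\rm ss}$, Lemma 5 completes the proof. ∎

To *contract $A$ with $B$* will mean to apply Lemma 7 with $r=1$, and then to apply Lemma 8 to the summands of $[A,B]$. All other summands are kept. The basic move is
$$\mathsf aX\oplus\mathsf bY\oplus C\ \succeq\ \mathsf c(X*Y)\oplus C.$$

### A configuration with exponential growth

Let $\lambda\geq 1$. Call a nonzero weighted module *$\lambda$-large* if its dimension is at least $\lambda^w$, where $w$ is its largest weight. If $X$ and $Y$ are $\lambda$-large, so is $X*Y$.

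**Proposition 9.** *For each colour $\mathsf e$, let $X_{\mathsf e}$ and $Y_{\mathsf e}$ be $\lambda$-large modules over $G$. Put $N=\bigoplus_{\mathsf e}(\mathsf eX_{\mathsf e}\oplus\mathsf eY_{\mathsf e})$. Then $\gamma(\mathcal B(N))\ge\lambda$.*

*Proof.* Contract $\bigoplus_{\mathsf e}\mathsf eX_{\mathsf e}$ with $\bigoplus_{\mathsf e}\mathsf eY_{\mathsf e}$, discarding the brackets of equal colours. This gives
$$\begin{aligned}N\ \succeq\ &\mathsf a(X_{\mathsf b}*Y_{\mathsf c})\oplus\mathsf a(X_{\mathsf c}*Y_{\mathsf b})\\ \oplus\ &\mathsf b(X_{\mathsf c}*Y_{\mathsf a})\oplus\mathsf b(X_{\mathsf a}*Y_{\mathsf c})\\ \oplus\ &\mathsf c(X_{\mathsf a}*Y_{\mathsf b})\oplus\mathsf c(X_{\mathsf b}*Y_{\mathsf a}).\end{aligned}$$
The right side again satisfies the hypothesis, and its smallest weight is at least twice that of $N$.

After $j$ steps we obtain $N\succeq N_j$, where $N_j$ has a $\lambda$-large summand with largest weight $w\ge2^j$. This summand embeds in $\mathcal B(N_j)$. Hence $d_{\mathcal B(N)}(w)\ge\lambda^w$ for arbitrarily large $w$. ∎

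### A configuration with superpolynomial growth

Let $N=(N_1,\dots,N_\theta)$ be a tuple of simple modules. Grade $\mathcal B(\bigoplus N_i)$ by $\mathbb Z^\theta$, placing $N_i$ in multidegree $\alpha_i$, the $i$-th basis vector. The *Cartan matrix* of $N$ is defined by $a_{ii}=2$ and
$$-a_{ij}=\sup\{r:(\operatorname{ad}N_i)^r(N_j)\ne0\}\qquad(i\ne j).$$
When these numbers are finite, the $i$-th *reflection* of $N$ has $N_i^*$ in position $i$ and $(\operatorname{ad}N_i)^{-a_{ij}}(N_j)$ in each position $j\ne i$.

We use the following special case of [HS2, Theorem 14.1.9]; see also [HS1]. It holds over any field.

> **Theorem (Heckenberger–Schneider).** Suppose that all iterated reflections of $N$ are defined and have the same Cartan matrix. Let $s_{i_1}\cdots s_{i_l}$ be a reduced word in the Weyl group of this matrix, and put $\beta_k=s_{i_1}\cdots s_{i_{k-1}}(\alpha_{i_k})$. Then $\mathcal B(\bigoplus N_i)$ contains nonzero submodules $N_{\beta_k}$ of multidegree $\beta_k$ such that multiplication
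> $$\langle N_{\beta_l}\rangle\otimes\dots\otimes\langle N_{\beta_1}\rangle\longrightarrow\mathcal B\big(\textstyle\bigoplus N_i\big)$$
> is injective. Here $\langle\,\cdot\,\rangle$ denotes the generated unital subalgebra.

**Proposition 10.** *Let $N_1,N_2,N_3$ be $M_{\mathsf a},M_{\mathsf b},M_{\mathsf c}$ in some order, placed in weights at most $4,5,6$ respectively. Then $R=\mathcal B(N_1\oplus N_2\oplus N_3)$ satisfies $d_R(4l^2)\ge2^l$ for all $l\geq 0$.*

*Proof.* Each $M_{\mathsf e}$ is simple and self-dual. Let $s$ and $t$ have different colours. Then
$$\operatorname{ad}_{v_s}v_t=\operatorname{ad}_{v_{gs}}v_{gt},$$
because both sides have image $v_s\otimes v_t+v_{gs}\otimes v_{gt}$ under $\Omega_2$. Also $v_s^2=0$ and $sv_s=v_s$, so $(\operatorname{ad}_{v_s})^2=0$. These two facts give $(\operatorname{ad}N_i)^2(N_j)=0$ for $i\ne j$.

By Lemma 8(2), $(\operatorname{ad}N_i)(N_j)$ is isomorphic to the third module. So every reflection permutes the three modules, up to isomorphism and ignoring weights. The Cartan matrix is always of affine type $\widetilde A_2$, with all off-diagonal entries equal to $-1$.

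Take the first $l$ letters of the periodic word $s_1s_2s_3s_1s_2s_3\cdots$. Let $\eta=\alpha_1+\alpha_2+\alpha_3$, and let $\tau$ be the cyclic shift $\alpha_i\mapsto\alpha_{i+1}$. Then $\beta_{k+1}=s_1\tau(\beta_k)$, and induction gives
$$\beta_{2j+1}=\alpha_1+j\eta,\qquad\beta_{2j+2}=\alpha_1+\alpha_2+j\eta.$$
All these roots are positive, so the word is reduced. Their weights are at most $15j+4$ and $15j+9$ respectively. In both cases $\beta_k$ has weight at most $8k-4$.

Choose $0\ne y_k\in N_{\beta_k}$. The $2^l$ products $y_l^{\epsilon_l}\cdots y_1^{\epsilon_1}$ with $\epsilon_k\in\{0,1\}$ are linearly independent. Each has weight at most $\sum_{k=1}^l(8k-4)=4l^2$. ∎

## 5. Folding along an involution

Let $W$ be a simply laced Weyl group. Over $\mathbb F_2$, the module $V_W$ has a basis $(x_s)$ indexed by the reflections, with $wx_s=x_{wsw^{-1}}$. We give it weight $1$.

In this section $g\in W$ is any involution, and $H$ is its centralizer. To each orbit $O$ of $\langle g\rangle$ on the set of reflections we attach an element $x_O\in\mathcal B_W$:

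| orbit $O$ | element $x_O$ | weight | degree |
|---|---|---|---|
| $\{s\}$ | $x_s$ | $1$ | $s$ |
| $\{s,t\}$ with $st=ts$ | $x_sx_t$ | $2$ | $st$ |
| $\{s,t\}$ with $st\ne ts$ | $x_sx_tx_s$ | $3$ | $sts$ |

These degrees lie in $H$. Let $\Phi(W,g)$ be the weighted module over $H$ with one basis vector for each orbit, of the listed weight and degree. The group $H$ permutes this basis as it permutes the orbits.

**Proposition 11.** $V_W\succeq\Phi(W,g)$.

*Proof.* **Step 1: Tate cohomology.** For a module $X$ over $W$, put
$$\overline X=\ker(1+g)/\operatorname{im}(1+g).$$
If $h\notin H$, then $X_h\oplus X_{ghg}$ is free over $\mathbb F_2\langle g\rangle$ and contributes nothing. Thus $\overline X=\bigoplus_{h\in H}\overline{X_h}$ is a module over $H$.

The map $\overline X\otimes\overline Y\to\overline{X\otimes Y}$ given by $\bar x\otimes\bar y\mapsto\overline{x\otimes y}$ is an isomorphism. Indeed, every representation of $\langle g\rangle$ is a sum of trivial and free ones, and a tensor product with a free one is free. This isomorphism respects braidings, since $\overline X$ is spanned by classes of $g$-invariant homogeneous vectors with degrees in $H$.

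Apply this in each weight to $R=\mathcal B_W$. We obtain a graded braided bialgebra $\overline R$ over $H$ with $\dim\overline R^m\le\dim R^m$. By Lemma 6, it suffices to show that the $x_O$ are well defined, and that their classes in $\overline R$ are primitive and linearly independent.

**Step 2: primitivity.** This is clear in weight $1$. In weight $2$ we have $x_sx_t=x_tx_s$, so $x_O$ is well defined and $g$-invariant. Moreover,
$$\Delta x_O=x_O\otimes1+1\otimes x_O+(1+g)(x_s\otimes x_t).\tag{3}$$

In weight $3$, put $p=x_s$, $q=x_t$ and $y=x_{sts}$. The involution $g$ exchanges $p$ and $q$ and fixes $y$. The kernel of $\Omega_2$ gives the relations
$$p^2=q^2=y^2=0,\qquad pq+yp+qy=0,\qquad qp+yq+py=0.$$
They imply
$$pqp=qyp=qpq=pyq.\tag{4}$$
So $x_O$ is well defined and $g$-invariant. We have $\Delta(pq)=pq\otimes1+p\otimes q+y\otimes p+1\otimes pq$. Multiplying on the right by $\Delta p$ gives
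$$\begin{aligned}\Delta x_O+x_O\otimes1+1\otimes x_O&=(pq+yp)\otimes p+py\otimes q+p\otimes qp+q\otimes pq\\&=(1+g)(py\otimes q+p\otimes qp).\end{aligned}\tag{5}$$
By (3) and (5), the class of every $x_O$ is primitive.

These formulas also show that $x_O\ne0$ in $R$. In (3) the last term is nonzero. In (5) the component $p\otimes qp+q\otimes pq$ is nonzero, because $\Omega_2(p\otimes q)\ne0$.

**Step 3: independence.** To a word $x_{s_1}\otimes\dots\otimes x_{s_m}$ attach three data: its length, the product $s_1\cdots s_m$, and the subgroup $\langle s_1,\dots,s_m\rangle$. Braidings preserve these data. Hence $R$ is a direct sum of subspaces indexed by them, and $g$ permutes the summands.

The summand containing $x_O$ is spanned by $x_O$. This is clear in weights $1$ and $2$. In weight $3$, the only words of length three in $p,q,y$ that have degree $sts$ and no equal adjacent letters are the four words in (4).

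Different orbits generate different subgroups, so they give different summands. Each of these summands is a line fixed by $g$. The classes of the $x_O$ in $\overline R$ are therefore linearly independent. ∎

## 6. Proof of Theorem 1

Take $W=S_n$ and $g=(12)(34)$. Put $F=\{5,\dots,n\}$, so that $H=\Gamma\times S_F$. Let $V_F$ be the span of the $x_{ij}$ with $i,j\in F$. Let $P_F$ be the permutation representation of $S_F$ with basis $(p_i)_{i\in F}$, placed in the trivial degree.

The orbits of $\langle g\rangle$ on transpositions are:

- the singletons $\{(ij)\}$ with $i,j\in F$;
- the singletons $\{(12)\}$ and $\{(34)\}$;
- the commuting pairs $\{(13),(24)\}$ and $\{(14),(23)\}$;
- for each $i\in F$, the noncommuting pairs $\{(1i),(2i)\}$ and $\{(3i),(4i)\}$, of degrees $(12)$ and $(34)$.

Proposition 11 therefore gives
$$V_n\ \succeq\ V_F\{1\}\oplus\mathsf a\mathbf 1\{1\}\oplus\mathsf b\mathbf 1\{2\}\oplus\mathsf aP_F\{3\}.\tag{6}$$

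The map $\Psi^2$ sends $x_{ij}\otimes p_k$ to $x_{ij}\otimes(ij)p_k$. So $[V_F,P_F]$ has basis $x_{ij}\otimes(p_i+p_j)$ and is isomorphic to $V_F$. In (6), contract $V_F\{1\}\oplus\mathsf b\mathbf 1\{2\}$ with $\mathsf aP_F\{3\}$. This yields
$$V_n\ \succeq\ \mathsf a\mathbf 1\{1\}\oplus\mathsf aV_F\{4\}\oplus\mathsf cP_F^{\rm ss}\{5\}.\tag{7}$$

By Lemma 5, $V_{n+1}\succeq V_n$. So it suffices to prove (a) for $n=6$ and (b) for $n=7$.

### Part (a)

For $n=6$ we have $P_F^{\rm ss}=\mathbf 1\oplus\mathbf 1$, and $V_F$ is one-dimensional. The group $S_F$ acts trivially on the right side of (7). Replacing $V_F$ by $\mathbf 1$ therefore does not change the braiding.

Now contract $\mathsf a\mathbf 1\{1\}$ with one copy of $\mathsf c\mathbf 1\{5\}$. We obtain
$$V_6\ \succeq\ M_{\mathsf a}\{4\}\oplus M_{\mathsf c}\{5\}\oplus M_{\mathsf b}\{6\}.$$
Proposition 10 with $l=\lfloor\sqrt m/2\rfloor$ proves (a).

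### Part (b)

For $n=7$ we have $S_F\cong S_3$. Put $U=V_F$, which has dimension $3$.

The centralizer of a transposition in $S_3$ has order $2$, so its only simple representation over $\mathbb F_2$ is trivial. Hence $U$ is the only simple module supported on the transpositions. It follows that
$$X*U\cong U*X\cong(\dim X)\,U$$
whenever $X$ is supported on even permutations. Also $U*U=E\oplus Q$, where $E$ has dimension $3$ and trivial degree, while $Q$ has dimension $6$ and is supported on the $3$-cycles.

Starting from the right side of (7), perform the following contractions in order. The last column shows the whole module after each step.

| contract | with | result |
|---|---|---|
| $\mathsf aU\{4\}$ | $\mathsf cP_F^{\rm ss}\{5\}$ | $\mathsf a\mathbf 1\{1\}\oplus3\,\mathsf bU\{9\}$ |
| $\mathsf a\mathbf 1\{1\}$ | $\mathsf bU\{9\}$ | $2\,\mathsf bU\{9\}\oplus\mathsf cU\{10\}$ |
| $\mathsf bU\{9\}$ | $\mathsf cU\{10\}$ | $\mathsf aE\{19\}\oplus\mathsf aQ\{19\}\oplus\mathsf bU\{9\}$ |
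| $\mathsf aQ\{19\}$ | $\mathsf bU\{9\}$ | $\mathsf aE\{19\}\oplus6\,\mathsf cU\{28\}$ |
| $\mathsf aE\{19\}$ | $\mathsf cU\{28\}$ | $3\,\mathsf bU\{47\}\oplus5\,\mathsf cU\{28\}$ |
| $\mathsf bU\{47\}$ | $2\,\mathsf cU\{28\}$ | $2\,\mathsf a(U*U)\{75\}\oplus2\,\mathsf bU\{47\}\oplus3\,\mathsf cU\{28\}$ |

The modules $(U*U)\{75\}$, $U\{47\}$ and $U\{28\}$ have dimensions $9$, $3$ and $3$. All three are $3^{1/47}$-large. Discard one copy of $\mathsf cU\{28\}$ and apply Proposition 9. This gives $\gamma(\mathcal B_7)\ge3^{1/47}$, which proves (b).

### Part (c)

We first construct large modules. Let $P_f$ be the permutation representation of $S_f$ with basis $p_1,\dots,p_f$, placed in the trivial degree.

**Lemma 12.** *For $2\le r\le f$,*
$$\dim\,(\operatorname{ad}V_f)^{r-1}(P_f)\ \ge\ \frac{f(f-1)\cdots(f-r+1)}r.$$

*Proof.* In $R=\mathcal B(V_f\oplus P_f)$, put $u_1=p_1$ and $u_{k+1}=\operatorname{ad}_{x_{k,k+1}}u_k$. The degree $h_k$ of $u_k$ is a $k$-cycle on $\{1,\dots,k\}$. The right side of the inequality is the number of $r$-cycles in $S_f$, and these are all conjugate. So it suffices to show that $u_r\ne0$.

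We have $u_2\ne0$, since $\Omega_2u_2=x_{12}\otimes(p_1+p_2)$. Let $2\le k<f$, and suppose $u_k\ne0$. The element $u_k$ lies in the braided Hopf subalgebra generated by the $x_{ij}$ and $p_i$ with $i,j\le k$. So the component of $\Delta u_k$ in $V_f\otimes R$ has the form $\sum_{i<j\le k}x_{ij}\otimes u_{ij}$.

Put $x=x_{k,k+1}$ and $s=(k,k+1)$. By (1), the component of $\Delta u_{k+1}$ in $V_f\otimes R$ is
$$x\otimes u_k+(sh_ks)x\otimes su_k+\sum_{i<j\le k}sx_{ij}\otimes\operatorname{ad}_xu_{ij}.$$
The permutation $sh_ks$ fixes $k$ and moves $k+1$, so $(sh_ks)x$ is a basis vector different from $x$. None of the basis vectors $sx_{ij}$ involves the index $k$. Thus the coefficient of $x$ in the first tensor factor is $u_k\ne0$, and so $u_{k+1}\ne0$. ∎

Now let $f=n-12$ and $2\le r\le f$. Let $S_f\subset S_F$ be the subgroup fixing eight chosen points of $F$. By (6) and Lemma 5,
$$V_n\ \succeq\ V_f\{1\}\oplus\mathsf aP_f\{3\}\oplus8\,\mathsf a\mathbf 1\{3\}\oplus\mathsf b\mathbf 1\{2\}.$$
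Put $X=\big((\operatorname{ad}V_f)^{r-1}(P_f)\big)^{\rm ss}$. Lemmas 7, 8(1) and 5 give
$$V_n\ \succeq\ \mathsf aX\{r+2\}\oplus8\,\mathsf a\mathbf 1\{3\}\oplus\mathsf b\mathbf 1\{2\}.$$
Perform the following four contractions.

| contract | with | result |
|---|---|---|
| $6\,\mathsf a\mathbf 1\{3\}$ | $\mathsf b\mathbf 1\{2\}$ | $\mathsf aX\{r+2\}\oplus2\,\mathsf a\mathbf 1\{3\}\oplus6\,\mathsf c\mathbf 1\{5\}$ |
| $2\,\mathsf a\mathbf 1\{3\}$ | $\mathsf c\mathbf 1\{5\}$ | $\mathsf aX\{r+2\}\oplus2\,\mathsf b\mathbf 1\{8\}\oplus5\,\mathsf c\mathbf 1\{5\}$ |
| $\mathsf aX\{r+2\}$ | $2\,\mathsf b\mathbf 1\{8\}\oplus4\,\mathsf c\mathbf 1\{5\}$ | $4\,\mathsf bX\{r+7\}\oplus2\,\mathsf cX\{r+10\}\oplus\mathsf c\mathbf 1\{5\}$ |
| $2\,\mathsf bX\{r+7\}$ | $\mathsf c\mathbf 1\{5\}$ | $2\,\mathsf aX\{r+12\}\oplus2\,\mathsf bX\{r+7\}\oplus2\,\mathsf cX\{r+10\}$ |

Proposition 9 and Lemma 12 now give
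$$\gamma(\mathcal B_n)\ \ge\ \left(\frac{f(f-1)\cdots(f-r+1)}r\right)^{1/(r+12)}.\tag{8}$$

It remains to choose $r$. Put $\ell=\sqrt{n\log n}$. If $n\le8\ell$, the lower bound in (c) is trivial. Otherwise $n>64\log n\ge64\log7>124$. Then $\ell>24$, and hence $2\sqrt{13}\,\ell+14<8\ell<n$.

Take $r=\lceil\sqrt{13}\,\ell\,\rceil$. The last inequality gives $r\le f-r$. Using (8) and $e^{-t}\ge1-t$, we obtain
$$\gamma(\mathcal B_n)\ \ge\ (f-r)^{1-\frac{13}{r+12}}\ \ge\ f-r-\frac{13\,n\log n}r\ \ge\ n-13-2\sqrt{13}\,\ell\ \ge\ n-8\ell.$$
Together with Section 2, this completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

The irreducible simply laced types with $h=6$ are $A_5$ and $D_4$. Every such type with $h\ge7$ contains $A_6$ or $D_5$. By Lemmas 4 and 5 and Theorem 1, it remains to treat $D_4$ and $D_5$ over $\mathbb F_2$.

Use the roots $\pm e_i\pm e_j$, and take $g=(12)(34)$ again. Label each reflection by a root, and let $\varepsilon$ range over $\pm1$. The module $\Phi(W,g)$ is the direct sum of the following submodules, where $Z$ occurs only for $D_5$.

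| submodule | orbits | weight |
|---|---|---|
| $A$ | $\{e_1-e_2\}$, $\{e_3-e_4\}$ | $1$ |
| $A'$ | $\{e_1+e_2\}$, $\{e_3+e_4\}$ | $1$ |
| $L$ | $\{e_1+\varepsilon e_3,\,e_2+\varepsilon e_4\}$, $\{e_1+\varepsilon e_4,\,e_2+\varepsilon e_3\}$ | $2$ |
| $Z$ | $\{e_1+\varepsilon e_5,\,e_2+\varepsilon e_5\}$, $\{e_3+\varepsilon e_5,\,e_4+\varepsilon e_5\}$ | $3$ |

The module $Z$ has two basis vectors of degree $(12)$ and two of degree $(34)$. Send each to the basis vector of $A$ of the same degree. This is a surjective morphism $Z\to A$ whose kernel is again isomorphic to $A$. By Lemma 5, we may replace $Z$ by $2A\{3\}$. Thus
$$V_W\succeq kA\oplus A'\oplus L,$$
where $k=1$ for $D_4$, $k=3$ for $D_5$, and weights are suppressed from the notation.

We describe the braiding of this module. On the span of $e_1,\dots,e_4$, the four degrees of $L$ are $\pm(13)(24)$ and $\pm(14)(23)$. Let $g'=s_{e_1+e_2}s_{e_3+e_4}$, which acts there as $-g$. The four degrees form a coset of $\langle g,g'\rangle$. The degrees act as follows.

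- The degrees of $L$ act trivially on $L$. They exchange the two basis vectors of $A$, and also the two basis vectors of $A'$.
- The degrees of $A$ and $A'$ act trivially on $A\oplus A'$.
- The degrees of $A$ permute the basis of $L$ by multiplying its degrees by $g$. The degrees of $A'$ do so by multiplying by $g'$.

These rules determine the braiding. They are also the rules for the module
$$k\,\mathsf a\mathbf 1\ \oplus\ M_{\mathsf a}\ \oplus\ \mathsf bM_{\mathsf b}$$
over $\Gamma\times G$ with $G=\Gamma$, where the uncoloured summand $M_{\mathsf a}$ is a module over the second factor. So the two braided vector spaces are isomorphic.

Contract the first two summands with the third. By Lemma 8,
$$V_W\ \succeq\ k\,\mathsf cM_{\mathsf b}\oplus\mathsf bM_{\mathsf c}.$$
These summands have bases indexed by the conjugacy classes $\mathsf c\times\mathsf b$ and $\mathsf b\times\mathsf c$ of $\Gamma\times\Gamma$. The elements of each class commute with one another. Conjugation by an element of one class multiplies the elements of the other by $(g,g)$. Splitting each class into its two cosets of $\langle(g,g)\rangle$ identifies this braided vector space with
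$$2k\,\mathsf a\mathbf 1\oplus2\,\mathsf b\mathbf 1.$$

**Type $D_4$.** Here $k=1$ and all weights equal $3$. One more contraction gives $M_{\mathsf a}\{3\}\oplus M_{\mathsf b}\{3\}\oplus M_{\mathsf c}\{6\}$. By Proposition 10, $\operatorname{GKdim}\mathcal B_W=\infty$.

**Type $D_5$.** Record the multiplicities of $\mathsf a\mathbf 1,\mathsf b\mathbf 1,\mathsf c\mathbf 1$ as a triple. A contraction replaces $i$ copies of one colour and $j$ copies of another by $ij$ copies of the third. Taking $(i,j)=(3,2),(3,3),(3,3),(2,2)$ in turn gives
$$(6,2,0)\succeq(3,0,6)\succeq(0,9,3)\succeq(9,6,0)\succeq(7,4,4).$$
In each colour, group four copies of $\mathbf 1$ into two modules of dimension $2$. These six modules are $2^{1/w}$-large, where $w$ is the largest weight that occurs. Proposition 9 gives $\gamma(\mathcal B_W)>1$. ∎
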